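\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\pl}{\mathsf{PL}}
\newcommand{\Top}{\operatorname{Top}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\mathrm{id}}

\title{Quasiconformal Maps That Are Indecomposable in Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Gehring's factorization problem has a negative answer on the ball, in every dimension at least $4$, when the factors are required to depend continuously on the map. In even dimensions no bound on the dilatation of the factors suffices: for every $K$ there is a compact family of uniformly bilipschitz diffeomorphisms of $\R^n$ that cannot be written continuously, on any open set, as a composition of $K$-quasiconformal maps.
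\end{abstract}

\maketitle

\section{Introduction}

This paper contains two results on continuous families of quasiconformal embeddings of a ball in $\R^n$. One restricts the topology of such a family. The other applies the restriction to the problem of factoring a map into maps of smaller dilatation.

The restriction is Theorem \ref{thm:bounded}. A family parametrized by a space $P$ determines a homotopy class of maps from $P$ to $\Top(n)$, the group of homeomorphisms of $\R^n$ fixing the origin. A bound on the dilatation limits the cup powers that this class can carry, and a bound close to $1$ forces the class to be linear.

The application is Theorems \ref{thm:main} and \ref{thm:small}. In every dimension $n\ge4$ there is a compact family of quasiconformal embeddings of the ball with no continuous factorization into nearly conformal maps. When $n$ is even, ``nearly conformal'' can be replaced by ``$K$-quasiconformal'' for any prescribed $K$. The number of factors is unrestricted, and the factors may pass through arbitrary Riemannian manifolds.

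These obstructions are local and include dimension $4$. They are, however, obstructions for families. We do not decide whether a \emph{single} quasiconformal map of the ball can fail to factor.

\subsection{History}

A planar quasiconformal map with Beltrami coefficient $\mu$ is factored by solving the Beltrami equation for the coefficients $(j/r)\mu$, $0\le j\le r$, and taking consecutive quotients. As $r$ grows, the dilatations of the quotients tend to $1$. The construction is continuous in the map: by Ahlfors and Bers \cite{AB}, normalized solutions converge locally uniformly when the coefficients are bounded away from $1$ in modulus and converge in measure. In particular, a compact family of uniformly bilipschitz maps of the plane that is continuous in $W^{1,1}_{\mathrm{loc}}$ factors continuously.

In higher dimensions the Beltrami system is overdetermined, and Gehring \cite{Geh} asked whether factorization survives. He and Liu \cite{HL} showed that the dilatations of the factors cannot always be made to multiply to the dilatation of the map. For the parallel bilipschitz problem, Freedman and He \cite{FH} treated the logarithmic spiral, Fletcher and Markovic \cite{FM} factored $C^1$ diffeomorphisms of spheres, and David, Romney and Schul \cite{DRS} obtained factorizations off sets of small measure.

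The closest earlier work is that of McMillan \cite{McM}. He proved that a nearly conformal map of closed manifolds is a limit of $\pl$-homeomorphisms, extending an argument of Shikata \cite{Shi}. He deduced from the Kirby--Siebenmann classification that some quasiconformal self-maps of $S^3\times S^{n-3}$, $n\ge5$, do not factor into nearly conformal maps. That obstruction is a cohomology class of the manifold, so it vanishes on a ball, and McMillan asks what happens there. We follow his plan, which he credits to Sullivan, of playing a rigidity statement against an example from differential topology.

Here is the form of the problem that we study. Let $P$ be a finite CW complex, $U\subset\R^n$ an open set and $M$ a smooth $n$-manifold. A \emph{family} is a continuous map $f\colon P\times U\to M$ such that each $f_s=f(s,\cdot)$ is injective.

\begin{definition}\label{def:fact}
A \emph{continuous $K$-small factorization} of a family $f\colon P\times U\to\R^n$ consists of
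\begin{itemize}
\item smooth $n$-manifolds $M_0,\dots,M_r$, with $M_0=M_r=\R^n$;
\item smooth Riemannian metrics $g_{j,s}$ on $M_j$, jointly continuous in $s\in P$ and the point of $M_j$, and Euclidean for $j=0,r$;
\item families $f^j\colon P\times U\to M_j$, with $f^0_s$ the inclusion and $f^r=f$,
\end{itemize}
such that each $f^j_s\circ(f^{j-1}_s)^{-1}$ is $K$-quasiconformal from $g_{j-1,s}$ to $g_{j,s}$.
\end{definition}

When $P$ is a point, this is a $K$-small factorization in the sense of \cite{McM}. The dependence of the factors on $s$ is only required to be continuous for locally uniform convergence.

\subsection{Families of bounded dilatation}

Call a family $h\colon P\times U\to\R^n$ \emph{pointed} if $0\in U$ and $h_s(0)=0$ for all $s$. Its germ along $P\times\{0\}$ determines a free homotopy class $[h]\in[P,\Top(n)]$, and composition of families corresponds to the product of classes (Section \ref{sec:families}).

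\begin{theorem}\label{thm:bounded}
Let $n\ge3$.
\begin{enumerate}
\item For every $K\ge1$ there is an integer $\ell=\ell(n,K)\ge1$ with the following property. If $h$ is a pointed family of $K$-quasiconformal embeddings and $u\in H^k(\Top(n);\Q)$ with $k>0$, then $([h]^*u)^\ell=0$.
\item There is $K_n>1$ such that the class of every pointed family of $K_n$-quasiconformal embeddings lies in the image of $[P,O(n)]$.
\end{enumerate}
The constants do not depend on $P$.
\end{theorem}

The proof combines compactness of quasiconformal maps with local contractibility of homeomorphism groups. Local contractibility has been a source of finiteness theorems since Cheeger and Kister \cite{CK}. The passage from a covering to a bound on cup products is that of Lusternik--Schnirelmann theory, and the general idea of limiting homotopy classes by dilatation is due to Gromov \cite{Gro}.

The restriction in (1) is useful because $\Top(n)$ has rational homotopy in an even degree, and this homotopy is carried by bilipschitz maps.

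\begin{theorem}\label{thm:sphere}
Let $n\ge4$ be even and put $d=3n-6$. There is a based map $F\colon S^d\to\Top(n)$, of infinite order in $\pi_d(\Top(n))$, whose values are uniformly bilipschitz diffeomorphisms. For every $K'>1$ there is $N$ such that each $F_s$ is a composition of $N$ diffeomorphisms of $\R^n$ that are $K'$-quasiconformal.
\end{theorem}

The existence of the homotopy class is due to Watanabe \cite{Wat1,Wat2}, together with Morlet's theorem when $n\ge6$ and a theorem of Lin and Xie \cite{LX} when $n=4$. We only add the observation that its usual representative has the stated metric properties.

\subsection{Indecomposable families}

The main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge4$ be even and let $K\ge1$. There are a finite complex $P$ and a family $f\colon P\times\R^n\to\R^n$ of uniformly bilipschitz diffeomorphisms, continuous in $W^{1,p}_{\mathrm{loc}}$ for all $p<\infty$, such that:
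\begin{enumerate}
\item for every $K'>1$, each $f_s$ is a composition of $K'$-quasiconformal diffeomorphisms of $\R^n$, with a number of factors independent of $s$;
\item there is no nonempty open set $U\subset\R^n$ on which the family has a continuous $K$-small factorization.
\end{enumerate}
\end{theorem}

By the Ahlfors--Bers theorem, no family with this regularity can behave in this way in the plane.

The family consists of all words of length at most $m$ in the maps $F_s$, parametrized by the James reduced product $J_m(S^d)$. The point of this choice is that the rational cohomology of $J_m(S^d)$ is generated by a single class $v$, with $v^m\ne0$. In any continuous factorization some factor must detect the sphere $S^d$. That factor then detects $v^m$, which Theorem \ref{thm:bounded}(1) forbids when $m$ is large.

For nearly conformal factors a sphere of parameters is enough, and odd dimensions are included.

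\begin{theorem}\label{thm:small}
Let $P=S^6$ if $n=4$ and $P=S^3$ if $n\ge5$. There is a family over $P$ of uniformly quasiconformal embeddings of the unit ball in $\R^n$ that has no continuous $K$-small factorization for any $K<K_n$.
\end{theorem}

\subsection{Structure of paper}

Sections \ref{sec:qc} and \ref{sec:families} collect background on quasiconformal maps and on families of embeddings. Theorem \ref{thm:bounded} is proved in Section \ref{sec:bounded}. Section \ref{sec:riem} converts a factorization through Riemannian manifolds into a product of homotopy classes. The sphere of Theorem \ref{thm:sphere} is constructed in Section \ref{sec:sphere}, and Section \ref{sec:proofs} proves Theorems \ref{thm:main} and \ref{thm:small}.

\subsection{Discussion}

Theorem \ref{thm:main} rules out, in even dimensions, any continuous substitute for the deformation $\mu\mapsto t\mu$, even one that only reduces the dilatation below a large fixed constant. It also shows that factorizations of the individual members of a compact family, with uniform bounds, need not be capable of being chosen coherently. This should be kept in mind in the chart-by-chart approach to the local problem proposed in \cite{McM}.

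The method has two limits. In odd dimensions $n\ge5$ we obtain only Theorem \ref{thm:small}, because we do not know a class of even degree to use in place of $F$. In dimension $3$ we obtain nothing, since $\Top(3)\simeq O(3)$ by Hatcher's theorem \cite{Hat83}.

\section{Quasiconformal mappings}\label{sec:qc}

\subsection{Dilatation}
An embedding $h$ between open subsets of Riemannian $n$-manifolds is \emph{$K$-quasiconformal} if it belongs to $W^{1,n}_{\mathrm{loc}}$ and, at almost every point, the largest singular value of $Dh$ is at most $K$ times the smallest. Both orientations are allowed. This is the linear dilatation. It bounds, and is bounded by, powers of the other standard dilatations, so the choice affects only the constants in our statements.

An $L$-bilipschitz map is $L^2$-quasiconformal. Composing with a $\lambda$-quasiconformal diffeomorphism multiplies the dilatation by at most $\lambda$.

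\subsection{Compactness}
Write $B_\rho$ for the open ball of radius $\rho$ about $0$, and $e_1,\dots,e_n$ for the standard basis. For $\rho>1$, call an embedding $q\colon B_\rho\to\R^n$ \emph{normalized} if $q(0)=0$ and $|q(e_1)|=1$. The following combines the standard convergence theorems with Liouville's theorem; see \cite[\S\S19--21, 37]{Vai} and \cite[Chapter 6]{GMP}.

\begin{theorem}\label{thm:compact}
Let $n\ge3$. Every sequence of normalized $K$-quasiconformal embeddings $B_\rho\to\R^n$ has a subsequence converging locally uniformly to an embedding $B_\rho\to\R^n$. If the dilatations tend to $1$, the limit is the restriction of a M\"obius transformation.
\end{theorem}

\begin{lemma}\label{lem:near}
Given $R\ge1$ and $\delta>0$, there are $\rho>2R$ and $K>1$ such that every normalized $K$-quasiconformal embedding of $B_\rho$ is within $\delta$ of an orthogonal map on $\overline B_R$.
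\end{lemma}

\begin{proof}
Otherwise there are counterexamples $q_i$ with $\rho_i\to\infty$ and $K_i\to1$. By Theorem \ref{thm:compact} and a diagonal argument, a subsequence converges locally uniformly on $\R^n$ to a M\"obius transformation that is finite on all of $\R^n$. The limit is therefore a similarity. It is normalized, so it is orthogonal, which is a contradiction.
\end{proof}

\section{Families of embeddings}\label{sec:families}

\subsection{Inverses and compositions}
If $f\colon P\times U\to M$ is a family, then $(s,x)\mapsto(s,f_s(x))$ is a homeomorphism onto an open subset of $P\times M$. To see that this map is open, take a small closed ball $D$ about $x_0$. In a chart, $f_{s_0}|_{\partial D}$ has degree $\pm1$ about $f_{s_0}(x_0)$. The degree is unchanged when the parameter and the point are moved slightly, so $f_s(D)$ contains a fixed neighborhood of $f_{s_0}(x_0)$ for all $s$ near $s_0$.

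Consequently the inverses $f_s^{-1}$ are jointly continuous. Since $P$ is compact, inverses and compositions of pointed families are pointed families on a ball of fixed radius.

\subsection{The space of embeddings}
Let $\E$ be the monoid of embeddings $\R^n\to\R^n$ fixing $0$. It contains the group $\Top(n)$, and both carry the compact-open topology. We use two classical results.

\begin{theorem}[Kister \cite{Kis}]\label{thm:kister}
The inclusion $\Top(n)\to\E$ is a homotopy equivalence.
\end{theorem}

\begin{theorem}[\v Cernavski\u\i\ \cite{Cer}, Edwards--Kirby \cite{EK}]\label{thm:lc}
The group $\Top(n)$ is locally contractible.
\end{theorem}

Theorem \ref{thm:lc} is usually stated for the full homeomorphism group of $\R^n$, which is homeomorphic to $\R^n\times\Top(n)$. Both theorems hold in every dimension, including $4$.

\begin{lemma}\label{lem:null}
Every point of $\E$ has an open neighborhood whose inclusion in $\E$ is null-homotopic.
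\end{lemma}

\begin{proof}
Let $\kappa\colon\E\to\Top(n)$ be a homotopy inverse of the inclusion. Given $e\in\E$, choose an open neighborhood $W$ of $\kappa(e)$ that contracts in $\Top(n)$. The inclusion of $\kappa^{-1}(W)$ in $\E$ is homotopic to the restriction of $\kappa$, hence to a constant.
\end{proof}

We identify the groups $[P,\E]$ and $[P,\Top(n)]$, and likewise the cohomology rings of the two spaces.

\subsection{The class of a family}
Fix a radial homeomorphism $\tau\colon\R^n\to B_1$ that is the identity on $B_{1/2}$. Put $\tau_\rho(x)=\rho\,\tau(x/\rho)$ and $\tau_\infty=\id$. Then $\rho\mapsto\tau_\rho$ is a continuous path in $\E$ for $\rho\in(0,\infty]$.

For a pointed family $h$ defined on $B_\rho$, let $[h]$ be the class of the map $s\mapsto h_s\circ\tau_\rho$. Varying $\rho$ shows that $[h]$ depends only on the germ of $h$ along $P\times\{0\}$. It also shows that, for a map $P\to\Top(n)$, this is the usual homotopy class.

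\begin{lemma}\label{lem:class}
Let $h,h'$ be pointed families over $P$.
\begin{enumerate}
\item We have $[h'\circ h]=[h'][h]$.
\item If $a>0$ and $c\colon P\to(0,\infty)$ is continuous, then the family $x\mapsto c(s)h_s(ax)$ has class $[h]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h'$ be defined on $B_{\rho'}$, and take $\rho$ so small that $h_s(B_\rho)\subset B_{\rho'/2}$ for all $s$. Then
\[ (h'_s\circ\tau_{\rho'})\circ(h_s\circ\tau_\rho)=h'_s\circ h_s\circ\tau_\rho , \]
which proves (1). Statement (2) follows from (1), because a family of positive dilations is homotopic to the identity.
\end{proof}

\section{Bounded dilatation and homotopy classes}\label{sec:bounded}

We prove Theorem \ref{thm:bounded}. By Lemma \ref{lem:class}(2), a pointed family can be rescaled, without changing its class or its dilatation, to a family of normalized embeddings of $B_\rho$ for any chosen $\rho>1$.

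\begin{proof}[Proof of (1)]
Let $C_K$ be the closure in $\E$ of the set of maps $q\circ\tau_2$, where $q\colon B_2\to\R^n$ is normalized and $K$-quasiconformal. By Theorem \ref{thm:compact}, $C_K$ is compact. By Lemma \ref{lem:null}, it is covered by finitely many open sets $V_1,\dots,V_\ell$, each null-homotopic in $\E$. The number $\ell$ depends only on $n$ and $K$.

The class of a pointed family $h$ of $K$-quasiconformal embeddings is represented by a map $\alpha\colon P\to C_K$. The open sets $P_i=\alpha^{-1}(V_i)$ cover $P$. If $u$ has degree $k>0$, then $\alpha^*u$ vanishes on each $P_i$, so it lifts to $H^k(P,P_i;\Q)$. The product of these $\ell$ lifts lies in $H^{k\ell}(P,P;\Q)=0$. Hence $(\alpha^*u)^\ell=0$.
\end{proof}

\begin{proof}[Proof of (2)]
Let $V$ be a neighborhood of $\id$ that is null-homotopic in $\E$. Its inclusion is then homotopic to the constant map with value $\id$. Choose $R\ge1$ and $\eta>0$ so that $V$ contains every element of $\E$ within $\eta$ of the identity on $\overline B_R$. Let $\delta>0$ be small, and let $\rho$ and $K_n=K$ be given by Lemma \ref{lem:near}.

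Let $h$ be a family of normalized $K_n$-quasiconformal embeddings of $B_\rho$. Each $h_s$ is within $\delta$ of an orthogonal map on $\overline B_R$. For small $\delta$, the matrix with columns $h_s(e_1),\dots,h_s(e_n)$ is therefore invertible. The orthogonal factor $A_s$ in its polar decomposition is continuous in $s$, and is within $C(n)\delta$ of that orthogonal map.

Thus $A_s^{-1}h_s$ is within $(1+C(n)R)\delta$ of the identity on $\overline B_R$, where $\tau_\rho$ is the identity. Choosing $\delta$ so that this quantity is less than $\eta$ gives $A_s^{-1}h_s\circ\tau_\rho\in V$ for all $s$. Hence $[h]=[A]$.
\end{proof}

\section{Factorizations through Riemannian manifolds}\label{sec:riem}

\subsection{Passing to Euclidean factors}
Suppose that a pointed family $f$ has a continuous $K$-small factorization. For each $j$, the tangent spaces of $M_j$ at the points $p_{j,s}=f^j_s(0)$ form a vector bundle $E_j$ over $P$. We call these the \emph{tangent bundles of the factorization}.

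\begin{lemma}\label{lem:euclid}
Suppose that all the $E_j$ are trivial, and let $K'>K$. Then there are pointed families $h^1,\dots,h^r$ of $K'$-quasiconformal embeddings with
\[ [f]=[h^r]\cdots[h^1]. \]
\end{lemma}

\begin{proof}
For $0<j<r$, choose linear isometries $\iota_{j,s}\colon\R^n\to(T_{p_{j,s}}M_j,g_{j,s})$ depending continuously on $s$. Let $\exp$ be the exponential map of a fixed complete metric on $M_j$, and put
\[ \chi^j_s(v)=\exp_{p_{j,s}}(\iota_{j,s}v). \]
The metric $(\chi^j_s)^*g_{j,s}$ is continuous in $(s,v)$ and Euclidean at $v=0$. By compactness of $P$, there is a ball on which all the $\chi^j_s$ are embeddings of dilatation at most $\sqrt{K'/K}$. Let $\chi^0_s=\chi^r_s=\id$, and define
\[ h^j_s=(\chi^j_s)^{-1}\circ f^j_s\circ(f^{j-1}_s)^{-1}\circ\chi^{j-1}_s . \]
On a small enough ball these are pointed families of $K'$-quasiconformal embeddings. Their composition equals $f$ near $P\times\{0\}$, so Lemma \ref{lem:class}(1) applies.
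\end{proof}

\subsection{Reduced products}
Let $n\ge4$ be even and $d=3n-6$, so that $d$ is even. The James reduced product $J_m=J_m(S^d)$ is the space of words of length at most $m$ in the points of $S^d$, with the base point acting as the empty word \cite{Jam}. It is a quotient of $(S^d)^m$ and a CW complex with one cell in each of the dimensions $0,d,\dots,md$. Its skeleta are the spaces $J_i$, with $J_1=S^d$ and $J_i/J_{i-1}=S^{id}$. Because $d$ is even,
\begin{equation}\label{eq:james}
H^*(J_m;\Q)=\Q[v]/(v^{m+1}),\qquad \deg v=d;
\end{equation}
see \cite[Proposition 3.22]{Hat}.

A based map $S^d\to S^d$ of degree $q$, applied to each letter, gives a self-map of $J_m$. This self-map preserves each $J_i$ and has degree $q^i$ on $J_i/J_{i-1}$. We call it a \emph{letterwise map of degree $q$}.

For even $n$, the positive-degree rational homotopy of $O(n)$ lies in degrees $3,7,\dots,2n-5$ and $n-1$. Hence
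\begin{equation}\label{eq:finite}
\pi_k(O(n))\ \text{ is finite for all } k\ge 3n-7=d-1 .
\end{equation}

\begin{lemma}\label{lem:trivial}
There is a letterwise map $\psi\colon J_m\to J_m$ of nonzero degree such that $\psi^*E$ is trivial for every real vector bundle $E$ of rank $n$ over $J_m$.
\end{lemma}

\begin{proof}
Suppose that $E$ is trivial over $J_{i-1}$, as it is for $i=1$. Then $E|_{J_i}$ is pulled back from a bundle over $J_i/J_{i-1}=S^{id}$, given by an element of $\pi_{id-1}(O(n))$. By \eqref{eq:finite} this group has finite order $q_i$. A letterwise map $\psi_i$ of degree $q_i$ multiplies the element by $q_i^i$, so $\psi_i^*E$ is trivial over $J_i$. By induction, $\psi=\psi_1\circ\dots\circ\psi_m$ has the required property.
\end{proof}

\section{A sphere of bilipschitz diffeomorphisms}\label{sec:sphere}

In this section $n\ge4$ is even, and we prove Theorem \ref{thm:sphere}.

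\subsection{Framed disc bundles}
Let $\Diff_\partial(D^n)$ be the group of diffeomorphisms of the unit disc that are the identity near its boundary, and let $B\Diff^{\mathrm{fr}}_\partial(D^n)$ classify the corresponding disc bundles with a vertical framing that is standard near the boundary.

A framed disc bundle over $S^j$ is topologically trivial, by the Alexander trick. Its vertical tangent microbundle therefore has two trivializations, one from the product structure and one from the framing. Their difference defines the \emph{scanning homomorphism}
\[ \pi_j\bigl(B\Diff^{\mathrm{fr}}_\partial(D^n)\bigr)\longrightarrow\pi_{j+n}(\Top(n)); \]
see \cite[\S2]{LX}. We use the following known result.

\begin{theorem}[Watanabe, Morlet, Lin--Xie]\label{thm:scan}
For even $n\ge4$ and $j=2n-6$, the image of the scanning homomorphism contains an element of infinite order.
\end{theorem}

Let us say how this follows from the sources. Watanabe \cite[Theorem 1.1]{Wat2} proves that Kontsevich's characteristic classes map $\pi_{k(n-3)}(B\Diff_\partial(D^n))\otimes\R$ onto the space $\mathcal A^{\mathrm{even}}_k\otimes\R$ of trivalent graphs. For $k=2$ this space is one-dimensional, spanned by the complete graph on four vertices. So $\pi_{2n-6}(B\Diff_\partial(D^n))$ has an element of infinite order. The obstruction to framing it lies in $\pi_{3n-7}(O(n))$, so by \eqref{eq:finite} a nonzero multiple can be framed.

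For $n\ge6$, Morlet's theorem \cite{BL}, \cite[Essay V]{KS} says that scanning induces an isomorphism $\pi_j(B\Diff_\partial(D^n))\cong\pi_{j+n}(\Top(n)/O(n))$ for $j\ge1$. The framed multiple therefore has image of infinite order. For $n=4$, Lin and Xie \cite[Theorem 1.4]{LX} prove that the Kontsevich invariant of a framed bundle over $S^k$ factors through its scanning class in $\pi_{k+4}(\Top(4))\otimes\Q$. This gives the same conclusion.

\subsection{The scanning class in coordinates}
Put $k=2n-7$ and $I=[0,1]$. A framed disc bundle over $S^{k+1}$ is given by two pieces of data. The first is a clutching function $\phi\colon I^k\to\Diff_\partial(D^n)$, with $\phi_a=\id$ for $a\in\partial I^k$. We extend each $\phi_a$ to $\R^n$ by the identity. The second is a null-homotopy of its derivative, that is, a continuous map
\[ A\colon I^k\times\R^n\times[0,1]\to GL_n(\R) \]
with $A(a,x,0)=D\phi_a(x)$, and with $A(a,x,t)=\id$ whenever $t=1$, $a\in\partial I^k$ or $|x|\ge1$. Choose $(\phi,A)$ as in Theorem \ref{thm:scan}.

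The topological trivialization comes from the Alexander isotopy
\[ \phi_{a,t}(y)=t\,\phi_a(y/t)\quad(0<t\le1),\qquad \phi_{a,0}=\id . \]
To compare it with the framing, we take the germs of this isotopy, linearize at $t=1$, and then follow $A$. Explicitly, for $(a,t,x)\in I^k\times[0,3]\times\R^n$ put
\[
F_{a,t,x}(v)=
\begin{cases}
\phi_{a,t}(x+v)-\phi_{a,t}(x), & 0\le t\le1,\\[3pt]
\dfrac{\phi_a(x+(2-t)v)-\phi_a(x)}{2-t}, & 1\le t<2,\\[8pt]
A(a,x,t-2)\,v, & 2\le t\le3,
\end{cases}
\]
and put $F_{a,t,\infty}=\id$.

This is a continuous map $I^k\times[0,3]\times(\R^n\cup\{\infty\})\to\Top(n)$. Continuity at $t=0$ follows from $|\phi_{a,t}(y)-y|\le2t$. At $t=2$ it follows from the continuity of $D\phi$. At $x=\infty$ it holds because $F_{a,t,x}$ is the identity on $B_R$ once $|x|\ge R+1$.

The map equals the identity when $a\in\partial I^k$, when $t\in\{0,3\}$, and when $x=\infty$. It therefore descends to a based map
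\[ F\colon S^{k+1}\wedge S^n=S^d\longrightarrow\Top(n). \]
Up to sign, this represents the scanning class of $(\phi,A)$. So it has infinite order.

\subsection{Metric properties}
Each $F_s$ is either the identity, one of the matrices $A(a,x,t)$, or a map $\sigma\circ\phi_a\circ\sigma'$ where $\sigma,\sigma'$ are similarities with reciprocal scale factors. The matrices lie in a compact subset of $GL_n(\R)$, and the $\phi_a$ form a $C^1$-compact family. Hence all the $F_s$ are diffeomorphisms and are $L$-bilipschitz for a single $L$.

Given $K'>1$, join $a$ to $\partial I^k$ by a segment and divide the segment into $N$ equal parts. By uniform continuity in the $C^1$ topology, for large $N$ this writes $\phi_a$ as a composition of $N$ diffeomorphisms of dilatation at most $K'$, with $N$ independent of $a$. The similarities can be absorbed into the first and last factors. The matrices are treated in the same way, using the paths $t\mapsto A(a,x,t)$. This completes the proof of Theorem \ref{thm:sphere}.

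We record one more property. As $(a,t,x)\to(a_0,t_0,x_0)$, the derivatives $DF_{a,t,x}$ converge to $DF_{a_0,t_0,x_0}$ locally uniformly off at most one point. The exceptional point is $-x_0$, and it occurs only when $t_0=0$.

\section{Indecomposable families}\label{sec:proofs}

\subsection{Maps from spheres}
For a map $\alpha\colon S^d\to\Top(n)$, let $\langle\alpha\rangle\in\pi_d(\Top(n),\id)$ be the class of $s\mapsto\alpha(*)^{-1}\alpha(s)$. It depends only on the free homotopy class of $\alpha$. For a pointwise product,
\begin{equation}\label{eq:add}
\langle\alpha\beta\rangle=c\langle\alpha\rangle+\langle\beta\rangle,
\end{equation}
where $c$ is the automorphism induced by conjugation by $\beta(*)^{-1}$.

The rational Hurewicz map of a path-connected topological group is injective, by the Cartan--Serre theorem \cite[Appendix]{MM}. So if $\langle\alpha\rangle$ has infinite order, there is $u\in H^d(\Top(n);\Q)$ with $\alpha^*u\ne0$.

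\subsection{Arbitrary dilatation in even dimensions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F$ be the map of Section \ref{sec:sphere}, and let $m=\ell(n,2K)$ be given by Theorem \ref{thm:bounded}(1). Since $F$ sends the base point to the identity, the formula
\[ f_{s_1s_2\cdots s_m}=F_{s_1}\circ F_{s_2}\circ\dots\circ F_{s_m} \]
defines a continuous map $f\colon J_m\to\Top(n)$ extending $F$. We take $P=J_m$.

The members of $f$ are $L^m$-bilipschitz diffeomorphisms, and statement (1) follows from Theorem \ref{thm:sphere}. As the parameters of the $m$ letters converge, the derivatives of the compositions stay bounded and converge off at most $m$ points. Dominated convergence gives continuity in $W^{1,p}_{\mathrm{loc}}$, and this continuity descends to the quotient $J_m$.

For (2), suppose that $f$ has a continuous $K$-small factorization on a nonempty open set $U$. Choose $x_0\in U$. Replacing $f_s$ by $v\mapsto f_s(x_0+v)-f_s(x_0)$, and translating the factorization accordingly, we may assume that $0\in U$. The homotopy class of $f$ is unchanged, as one sees by moving $x_0$ to $0$ along a segment.

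Let $\psi$ be the map of Lemma \ref{lem:trivial}, of degree $q\ne0$. Pulling back the factorization by $\psi$ gives a continuous $K$-small factorization of the family $f_{\psi(s)}$ whose tangent bundles are all trivial. By Lemma \ref{lem:euclid},
\[ [f\circ\psi]=[h^r]\cdots[h^1]\quad\text{in }[J_m,\Top(n)], \]
where the $h^j$ are pointed families of $2K$-quasiconformal embeddings.

Restrict this identity to $J_1=S^d$. The left side gives $q\langle F\rangle$, which has infinite order. By \eqref{eq:add}, the restriction of some $[h^j]$ also has infinite order. Hence there is $u\in H^d(\Top(n);\Q)$ such that $[h^j]^*u$ is nonzero on $S^d$.

By \eqref{eq:james}, $[h^j]^*u=\lambda v$ for some rational $\lambda\ne0$. Therefore
\[ ([h^j]^*u)^m=\lambda^mv^m\ne0 . \]
This contradicts Theorem \ref{thm:bounded}(1) and the choice of $m$.
\end{proof}

\subsection{Small dilatation}

\begin{proof}[Proof of Theorem \ref{thm:small}]
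Let $K<K_n$. Lemma \ref{lem:euclid} and Theorem \ref{thm:bounded}(2) have the following consequence: if a pointed family has a continuous $K$-small factorization with trivial tangent bundles, then its class comes from $O(n)$.

For $n=4$, take the restriction of $F$ to the unit ball, a family over $S^6$. Suppose that it had a continuous $K$-small factorization. Lemma \ref{lem:trivial} with $m=1$ would then show that a nonzero multiple of $\langle F\rangle$ comes from $\pi_6(O(4))$. That group is finite, while $\langle F\rangle$ has infinite order, a contradiction.

For $n\ge5$, let $M=S^3\times S^{n-3}$. Let $g\colon M\to M$ be the quasiconformal homeomorphism of \cite[\S7]{McM}, which is not isotopic to a $\pl$-homeomorphism. It induces an isomorphism between the topological microbundles underlying $TM$ and $g^*TM$. The obstruction to deforming this isomorphism stably to a $\pl$ one is a class
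\[ \Delta\in H^3(M;\pi_3(\Top/\pl))=H^3(M;\Z/2). \]
By the Kirby--Siebenmann classification \cite[Essay IV]{KS}, $\Delta$ vanishes only if $g$ is isotopic to a $\pl$-homeomorphism. So $\Delta\ne0$. The group $H_3(M;\Z/2)$ is generated by the three-dimensional sphere factors of $M$, so $\Delta$ is nonzero on one such sphere $\Sigma$.

Every vector bundle of rank $n$ over $S^3$ is trivial, since $\pi_2(O(n))=0$. Choose orthonormal framings of $TM$ and $g^*TM$ over $\Sigma$. Write $g$ in the resulting exponential charts centered at $s$ and $g(s)$, for $s\in\Sigma$. After rescaling, this gives a pointed family $f$ over $\Sigma$ of uniformly quasiconformal embeddings of the unit ball.

By construction, the image of $[f]$ in $\pi_3(\Top/\pl)$ is $\Delta|_\Sigma\ne0$. Hence $[f]$ does not come from $O(n)$. The tangent bundles of any factorization over $S^3$ are trivial, so $f$ has no continuous $K$-small factorization.
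\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} L. V. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. (2) \textbf{72} (1960), 385--404.

\bibitem{BL} D. Burghelea and R. Lashof, \emph{The homotopy type of the space of diffeomorphisms. I, II}, Trans. Amer. Math. Soc. \textbf{196} (1974), 1--50.

\bibitem{Cer} A. V. \v Cernavski\u\i, \emph{Local contractibility of the group of homeomorphisms of a manifold}, Mat. Sb. (N.S.) \textbf{79(121)} (1969), 307--356.

\bibitem{CK} J. Cheeger and J. M. Kister, \emph{Counting topological manifolds}, Topology \textbf{9} (1970), 149--151.

\bibitem{DRS} G. C. David, M. Romney and R. Schul, \emph{Factorization and piecewise affine approximation of bi-Lipschitz mappings on large sets}, arXiv:2409.05825.

\bibitem{EK} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. (2) \textbf{93} (1971), 63--88.

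\bibitem{FM} A. Fletcher and V. Markovic, \emph{Decomposing diffeomorphisms of the sphere}, Bull. Lond. Math. Soc. \textbf{44} (2012), 599--609.

\bibitem{FH} M. H. Freedman and Z.-X. He, \emph{Factoring the logarithmic spiral}, Invent. Math. \textbf{92} (1988), 129--138.

\bibitem{Geh} F. W. Gehring, \emph{Topics in quasiconformal mappings}, Proceedings of the International Congress of Mathematicians (Berkeley, 1986), Amer. Math. Soc., 1987, 62--80.

\bibitem{GMP} F. W. Gehring, G. J. Martin and B. P. Palka, \emph{An Introduction to the Theory of Higher-Dimensional Quasiconformal Mappings}, Math. Surveys Monogr. 216, Amer. Math. Soc., 2017.

\bibitem{Gro} M. Gromov, \emph{Homotopical effects of dilatation}, J. Differential Geom. \textbf{13} (1978), 303--310.

\bibitem{Hat83} A. Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq O(4)$}, Ann. of Math. (2) \textbf{117} (1983), 553--607.

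\bibitem{Hat} A. Hatcher, \emph{Algebraic Topology}, Cambridge University Press, 2002.

\bibitem{HL} Z. He and J. Liu, \emph{Factoring the higher dimensional quasiconformal mappings}, Trans. Amer. Math. Soc. \textbf{372} (2019), 5341--5353.

\bibitem{Jam} I. M. James, \emph{Reduced product spaces}, Ann. of Math. (2) \textbf{62} (1955), 170--197.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Ann. of Math. Stud. 88, Princeton University Press, 1977.

\bibitem{Kis} J. M. Kister, \emph{Microbundles are fibre bundles}, Ann. of Math. (2) \textbf{80} (1964), 190--199.

\bibitem{LX} J. Lin and Y. Xie, \emph{Configuration space integrals and formal smooth structures}, arXiv:2310.14156.

\bibitem{McM} B. B. McMillan, \emph{Indecomposable quasiconformal maps of manifolds}, arXiv:2605.21894.

\bibitem{MM} J. W. Milnor and J. C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. (2) \textbf{81} (1965), 211--264.

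\bibitem{Shi} Y. Shikata, \emph{On a distance function on the set of differentiable structures}, Osaka J. Math. \textbf{3} (1966), 65--79.

\bibitem{Vai} J. V\"ais\"al\"a, \emph{Lectures on $n$-Dimensional Quasiconformal Mappings}, Lecture Notes in Math. 229, Springer, 1971.

\bibitem{Wat1} T. Watanabe, \emph{Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$}, arXiv:1812.02448.

\bibitem{Wat2} T. Watanabe, \emph{Addendum to: Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$ (homological interpretation)}, arXiv:2109.01609.

\end{thebibliography}
\end{document}
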